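\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\renewcommand{\Re}{{\rm Re}\,}

\title{\bf An infinite energy cascade for the\\ Euler-Korteweg equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global classical solutions of the Euler-Korteweg system on the circle which are initially arbitrarily small in a given Sobolev space $H^s$, and whose $H^s$ norm tends to infinity like a power of $t$. The density converges uniformly to a constant, while the whole energy escapes to infinite frequency. The capillarity and the pressure are explicit: in Lagrangian coordinates the system is the good Boussinesq equation with a large even power, or equivalently a polynomial Schr\"odinger equation. For these equations we thus answer Bourgain's question on the existence of unbounded Sobolev orbits.
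\end{abstract}

\section{Introduction}

A capillary fluid with density $\rho>0$ and velocity $\phi_x$ evolves on $\T:=\R/2\pi\Z$ according to the Euler-Korteweg (EK) system
\begin{equation}\label{EK}
\begin{cases}
\pa_t\rho+(\rho\phi_x)_x=0\\
\pa_t\phi+\frac12\phi_x^2+g(\rho)=K(\rho)\rho_{xx}+\frac12K'(\rho)\rho_x^2\,,
\end{cases}
\end{equation}
where $g$ and $K>0$ are smooth functions on $\R^+$.

The local Cauchy theory on $\R^d$ is due to Benzoni-Gavage, Danchin and Descombes \cite{BDD}. On $\T^d$, Berti, Maspero and Murgante \cite{BMM} proved local well posedness in $H^s$ for $s>2+\frac d2$, as a first step towards the long time dynamics on the circle. Small irrotational solutions on $\R^d$, $d\ge3$, disperse when $g'>0$ \cite{AH}. On a torus nothing disperses, and the energy controls only the $H^1$ norm. Under non-resonance conditions, normal forms bound the higher norms on long but finite time intervals, see \cite{FIM} for the quantum case. Whether they can be unbounded is an instance of a problem of Bourgain \cite{B3}: does a Hamiltonian equation, such as a nonlinear Schr\"odinger equation (NLS) on a torus, have a global solution with $\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty$ for some $s>1$?

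After the work of Kuksin \cite{K}, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained growth by an arbitrarily large \emph{finite} factor for the cubic NLS on $\T^2$; see also \cite{GK,GHP}. Finite growth is also known for the (EK)-system with $K=\kappa/\rho$ on higher dimensional tori \cite{GS}, see also \cite{CGIS}, and on the circle for a quasi-linear equation with sublinear dispersion \cite{MM}. Unbounded orbits are known for equations with a specially designed nonlocal linear part or nonlinearity \cite{B1,B2,H}, for the integrable, non-dispersive Szeg\H o equation \cite{GG}, and for the cubic NLS on the non-compact manifolds $\R\times\T^d$, $d\geq2$ \cite{HPTV}. We know of no earlier example for an autonomous Hamiltonian differential equation on the circle with superlinear dispersion.

\smallskip

We give such an example. For an odd integer $p$ let
\begin{equation}\label{Kg}
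K(\rho):=\rho^{-5},\qquad g(\rho):=-v^{p-1}-\tfrac{p-1}{p}\,v^p,\qquad v:=\rho^{-1}-1\,.
\end{equation}
This $K$ is the classical capillarity which is constant in Lagrangian coordinates, and the pressure is $-v^{p-1}$. We use the homogeneous norms $\|f\|_\sigma^2:=\sum_{k\neq0}|k|^{2\sigma}|f_k|^2$.

\begin{theorem}{\bf (Infinite cascade on $\T$)}\label{thm:0}
Let $s\ge3$ be an integer. There is $p_0(s)$ such that, for any odd $p\ge p_0(s)$ and any $\eps>0$, system \eqref{EK}-\eqref{Kg} has a solution
\[
(\rho,\phi)\in C^0\big([0,\infty),H^s\times H^s\big)\cap C^1\big([0,\infty),H^{s-2}\times H^{s-2}\big)
\]
with mean density $1$, $\frac12\le\rho\le2$ and $\|\rho(0)\|_s+\|\phi(0)\|_s\le\eps$, such that, as $t\to+\infty$,
\begin{equation}\label{growth}
\|\rho(t)\|_\sigma+\|\phi(t)\|_\sigma=t^{\frac{\sigma-1}{p-2}+o(1)}\,,\qquad\forall\,\sigma\in[1,s]\,.
\end{equation}
Moreover $\|\rho(t)-1\|_{L^\infty}$ and the oscillation of $\phi(t)$ are at most $t^{-\frac1{p-2}+o(1)}$.
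\end{theorem}

These solutions belong to the class of \cite{BMM}. Regarded as functions of one coordinate, they solve the (EK)-system on $\T^d$ for every $d$.

In Lagrangian coordinates \eqref{EK}-\eqref{Kg} becomes the good Boussinesq equation $v_{tt}+v_{yyyy}=(v^{p-1})_{yy}$, see \cite{BS}. For functions with zero average this is the Schr\"odinger equation
\begin{equation}\label{NLS}
iu_t+u_{yy}=\Pi_0^\perp(\Re u)^{p-1},\qquad v=\Re u\,,\quad y\in\T\,,
\end{equation}
where $\Pi_0^\perp$ removes the average. The projector can be dropped by adding to $u$ an imaginary function of time. We shall deduce Theorem \ref{thm:0} from the next statement.

\begin{theorem}\label{thm:1}
For $s,p,\eps$ as above, \eqref{NLS} has a solution $u\in C^0([0,\infty),H^s)$ with zero average, $\|u(0)\|_s\le\eps$ and $\sup_t\|u(t)\|_{L^\infty}\le\eps$. As $t\to+\infty$ the norm $\|u(t)\|_1$ has a positive limit, and
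\[
\|u(t)\|_{L^\infty}\le t^{-\frac1{p-2}+o(1)},\qquad \|u(t)\|_\sigma=t^{\frac{\sigma-1}{p-2}+o(1)},\quad\forall\,\sigma\in[1,s]\,.
\]
\end{theorem}

We add three remarks.
\begin{enumerate}
\item The decay exponent is optimal. Indeed $\frac d{dt}\|u\|_0\ge-\|u\|_{L^\infty}^{p-2}\|u\|_0$, so a nonzero solution which tends to $0$ has $\int^\infty\|u\|_{L^\infty}^{p-2}dt=\infty$.
\item One may add to $v^{p-1}$ any real polynomial vanishing to order $3p-5$, since this only changes the remainder in Lemma \ref{lem:av}. The potential energy can thus be made bounded below, so that all $H^1$ solutions of \eqref{NLS} are global.
\item The exponent $p$ is large and depends on $s$. The proof uses the exact dispersion law $k^2$, hence the degeneracy of the pressure at $\rho=1$. We do not obtain $C^\infty$ data, and we do not treat general $K$ or the gauge invariant NLS.
\end{enumerate}

We now describe the proof. The integers $k_n=(-2)^n$ satisfy
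\[
k_n=2k_{n-1}+8k_{n-2}\,,\qquad k_n^2=2k_{n-1}^2+8k_{n-2}^2\,.
\]
Hence ten quanta can merge resonantly into one of higher frequency. Since $p$ is odd, the resonant Hamiltonian contains no frequency shifts which would stop this process. There are three difficulties.

First, \emph{nothing may be left behind}. At constant energy the amplitude at frequency $N$ is $1/N$, and any remainder at low frequency would eventually dominate the dynamics. We therefore construct the solution backwards from $t=+\infty$, as in \cite{HPTV}, around a resonant solution in which every mode tends to zero.

Second, the set $\{k_n\}$ has many other resonances. We perturb the $k_n$ generically, in the spirit of \cite{CKSTT}, and restore each resonance by auxiliary modes. An auxiliary mode which is too high to be present in $H^s$ data is produced by a finite cascade of its own. The outcome is a network of resonances, built in the Appendix. Each resonance contains almost $p$ low modes of its own, called clocks, which decide when it acts. The resulting system resembles the dyadic models of turbulence \cite{KP}. The idea of programming a cascade by elementary gates comes from \cite{T}, but here they must be realized inside a given local equation.

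Third, the linearized flow is unstable. Backwards in time, real perturbations grow at most with exponent $8/5$, and imaginary ones with exponent $1/10$. The first error of averaging would be too large for the real directions, but it is purely imaginary.

\smallskip

Throughout, $q:=p-2$. We denote by $C_*$ constants which depend only on $s$, and we take $p$ large with respect to them. The constants $C$, and those implicit in $\lesssim$, may depend also on $p$ and on the network, but not on $t$ or $\eps$.

\section{Functional setting and averaging}

For sequences $b=(b_k)_{k\in\Z\setminus\{0\}}$ we set $|b|_\sigma:=\sum|k|^\sigma|b_k|$ and $\|b\|_\sigma^2:=\sum|k|^{2\sigma}|b_k|^2$. We call $\ell^1$ and $h^\sigma$ the spaces with norms $|\ |_0$ and $\|\ \|_\sigma$. Note that $|b|_0\lesssim\|b\|_1$.

A \emph{field of degree $n$} is a finite sum of maps
\[
Z(t,b)_k=\sum_{\iota_1k_1+\dots+\iota_nk_n=k}c\,e^{i\omega t}\,b_{k_1}^{\iota_1}\cdots b_{k_n}^{\iota_n}\,,\qquad b^+:=b,\quad b^-:=\bar b\,,
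\]
where $\iota_j=\pm$ are fixed signs, $c=c(k_1,\dots,k_n)$ is bounded and $\omega=\omega(k_1,\dots,k_n)\in\Z$. The field is \emph{real}, resp. \emph{imaginary}, if all the coefficients $c$ are. Its average $\langle Z\rangle$ consists of the terms with $\omega=0$. The field $\pa_t^{-1}Z$ consists of the other terms, divided by $i\omega$. If $Z'$ has degree $n'$ and $D$ is the real differential in $b$, then $DZ[Z']$ is a field of degree $n+n'-1$. By Young's inequality the associated multilinear maps satisfy, for $\sigma\ge0$,
\begin{equation}\label{tame}
|Z(b^1,\dots,b^n)|_0\lesssim\prod_j|b^j|_0\,,\qquad
\|Z(b^1,\dots,b^n)\|_\sigma\lesssim\sum_j\|b^j\|_\sigma\prod_{j'\ne j}|b^{j'}|_0\,.
\end{equation}

\begin{lemma}{\bf (Averaging)}\label{lem:av}
Let $X$ be a real field of degree $q+1$ and $X_1:=\langle X\rangle$. There are fields $Y_1,Y_2$ of degrees $q+1$, $2q+1$, an autonomous imaginary field $X_2$ of degree $2q+1$, and a map $R(t,\beta)$, defined for small $|\beta|_0$, with the following properties. The map $R$ is continuous, locally Lipschitz in $\beta$ on $\ell^1$ and on $h^s$, and $\|R(t,\beta)\|_s\lesssim|\beta|_0^{3q}\|\beta\|_s$. If
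\begin{equation}\label{NF}
\dot\beta=X_1(\beta)+X_2(\beta)+R(t,\beta)\,,
\end{equation}
then $b:=\beta+Y_1(t,\beta)+Y_2(t,\beta)$ solves $\dot b=X(t,b)$.
\end{lemma}

\begin{proof}
The fields $Y_1:=\pa_t^{-1}X$ and $Z:=DX[Y_1]-DY_1[X_1]$ are imaginary. Put $X_2:=\langle Z\rangle$, $Y_2:=\pa_t^{-1}Z$ and $Y:=Y_1+Y_2$. In
\[
N:=X(t,\beta+Y)-\pa_tY-(I+DY)[X_1+X_2]
\]
the terms of degree $q+1$ and $2q+1$ cancel, and the others have degree at least $3q+1$. We take $R:=(I+DY)^{-1}N$. The inverse is given by a Neumann series, and the bounds follow from \eqref{tame}.
\end{proof}

\section{Lagrangian coordinates and complex form}

\begin{proof}[{\bf Proof of Theorem \ref{thm:0}, assuming Theorem \ref{thm:1}}]
Write $u=v+i\psi$, so that $v_t=-\psi_{yy}$ and $\psi_t=v_{yy}-\Pi_0^\perp v^{p-1}$. For small $\eps$ the relations $\chi_y=1+v$, $\chi_t=-\psi_y$, $\chi(0,0)=0$ define diffeomorphisms $x=\chi(t,y)$ of $\T$. We define the density and the velocity $U$ by
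\[
\rho\circ\chi:=(1+v)^{-1},\qquad U\circ\chi:=-\psi_y\,.
\]
Then $\rho_t+(\rho U)_x=0$. Since $\pa_x=(1+v)^{-1}\pa_y$, \eqref{Kg} gives
\[
K\rho_{xx}+\tfrac12K'\rho_x^2=\tfrac12v_y^2-(1+v)v_{yy}\,,\qquad \pa_xg(\rho)=-(v^{p-1})_y\,.
\]
Therefore
\[
U_t+UU_x=-v_{yyy}+(v^{p-1})_y=\pa_x\big(K\rho_{xx}+\tfrac12K'\rho_x^2-g\big)\,.
\]
The integral $\int U\,dx=-\int v\psi_y\,dy$ is constant and tends to $0$, so it vanishes. Thus $U=\phi_x$, and \eqref{EK} holds for a suitable choice of the average of $\phi$.

For an integer $\sigma\in[1,s]$, the functions $\pa_x^\sigma\rho$ and $\pa_x^\sigma\phi$ are sums of products of derivatives of $v,\psi$ of total order $\sigma$, with coefficients smooth in $v$. By the Gagliardo-Nirenberg inequalities, $\|\rho\|_\sigma+\|\phi\|_\sigma\lesssim\|u\|_\sigma$. For $\sigma=1$ the two sides are comparable. Since $(\phi\circ\chi)_y=-(1+v)\psi_y$, the oscillation of $\phi$ is $\lesssim\|u\|_{L^\infty}(1+\|u\|_1)$. Both bounds in \eqref{growth} now follow by interpolation. Continuity in $H^s$ follows from $\chi-y\in C^0([0,\infty),H^{s+1})$, and the $C^1$ regularity from \eqref{EK}.
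\end{proof}

We next write \eqref{NLS} in Fourier variables. Set
\[
E_k:=e^{i(ky-k^2t)},\qquad B:=\sum_{k\ne0}b_kE_k\,,\qquad u=i\mu B\,,
\]
where $\mu\in\R$ solves $-\mu^{q}(i/2)^{p-1}=1/(p-1)!$. This is possible because $p$ is odd. Then \eqref{NLS} reads
\begin{equation}\label{X}
\dot b_k=X(t,b)_k:=\frac1{(p-1)!}\,\frac1{2\pi}\int_\T(B-\bar B)^{p-1}\bar E_k\,dy\,.
\end{equation}
This is a real field of degree $q+1$. From now on $X_1,X_2,R$ are given by Lemma \ref{lem:av} for this $X$.

\section{The infinite cascade}

\subsection{The resonant network}

Let $\Lambda\subset\Z\setminus\{0\}$; its elements are called modes. For a finitely supported integer vector $\tau=\sum_{k\in\Lambda}\tau_ke_k$ we put
\[
|\tau|:=\sum|\tau_k|\,,\qquad L(\tau):=\sum\tau_kk\,,\qquad Q(\tau):=\sum\tau_kk^2\,.
\]
A \emph{link} $\ell$ consists of an \emph{output} $c(\ell)\in\Lambda$ and of \emph{inputs} $k\in\Lambda\setminus\{c(\ell)\}$, with multiplicities $\nu_{\ell k}\ge1$, such that
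\[
\tau_\ell:=\sum_k\nu_{\ell k}e_k-e_{c(\ell)}\qquad\text{satisfies}\qquad|\tau_\ell|=p\,,\quad L(\tau_\ell)=Q(\tau_\ell)=0\,.
\]
We set $\nu_{\ell k}:=0$ if $k$ is not an input of $\ell$. The next result is proved in the Appendix.

\begin{proposition}{\bf (Network)}\label{prop:net}
For any large odd $p$ there are a set $\Lambda$, an infinite family of links, and weights $J_\ell^0\in(0,1]$ such that:
\begin{itemize}
\item[\rm(N1)] Each link has $r_\ell\ge p-C_*$ inputs, called \emph{clocks}, which have multiplicity one and belong to no other link. Its other inputs have multiplicity at least two. Each mode $k$ is an input of one or two links, and the output of at most one link, denoted by $\ell(k)$. Passing repeatedly from a link to the links which produce its inputs, one meets finitely many links.
\item[\rm(N2)] $J^0_{\ell(k)}=\sum_\ell\nu_{\ell k}J^0_\ell$ for every output $k$. The weights of two links with a common mode differ by a factor at most $36$. For $j\ge1$ there are $\lesssim j^C$ links with $J^0_\ell\ge4^{-j}$.
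\item[\rm(N3)] $|c(\ell)|\le(J_\ell^0)^{-1/2}$. If an input $k$ of $\ell$ is not an output, then $|k|\lesssim(J_\ell^0)^{-1/(4s)}$.
\item[\rm(N4)] If $|\tau|\le p-1$ and $2Q(\tau)-L(\tau)^2$ is the square of an integer, then $\tau=\tau_0$ or $\tau=\tau_0\pm\tau_\ell$ for some link $\ell$, where $\tau_0$ is of the form $0$, $e_k$ or $e_k+e_{k'}$.
\end{itemize}
\end{proposition}

We associate with each link the monomials
\[
\Phi_\ell(a):=\prod_k\frac{a_k^{\nu_{\ell k}}}{\nu_{\ell k}!}\,,\qquad F_\ell(a):=a_{c(\ell)}\Phi_\ell(a)\,.
\]
By (N1), their coefficients lie in $[1/C_*,1]$. Terms indexed by $\ell(k)$ are understood to be zero when $k$ is not an output.

\begin{lemma}\label{lem:res}
Let $a\in\ell^1$ be real and supported in $\Lambda$. Then $X_1(a)$ is real and supported in $\Lambda$, and
\begin{equation}\label{X1}
X_1(a)_k=\Phi_{\ell(k)}-\sum_{\ell:\ \nu_{\ell k}>0}\pa_{a_k}F_\ell\,,\qquad k\in\Lambda\,.
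\end{equation}
For any real $\xi,\eta\in h^0$, with arbitrary support,
\begin{equation}\label{DX1}
DX_1(a)[\xi+i\eta]=(\sA-\sS)\xi+i(\sA+\sS)\eta\,.
\end{equation}
Here $\sA$ is real and skew-symmetric, and $\sS$ is the sum over $\ell$ of the Hessians of $F_\ell$ with respect to the inputs of $\ell$.
\end{lemma}

\begin{proof}
Let $V:=\sum a_k(E_k-\bar E_k)$. Each monomial of $V^n$ is a real multiple of $e^{i(L(\tau)y-Q(\tau)t)}$, where $\tau_k$ is the number of factors $E_k$ minus the number of factors $\bar E_k$. We have $|\tau|\le n$ and $|\tau|\equiv n$ mod $2$. If $|\tau|=n$, the monomial is determined by $\tau$.

A monomial of $V^{p-1}$ contributes to $X_1(a)_k$ only if $L(\tau)=k\neq0$ and $Q(\tau)=k^2$. In (N4) the identity $L^2=Q\ne0$ forces $\tau_0=e_k$ with $k\in\Lambda$. Since $|\tau|$ is even and at most $p-1$, either $\tau=e_k+\tau_\ell$ with $k=c(\ell)$, or $\tau=e_k-\tau_\ell$ with $k$ an input of $\ell$. The multinomial formula gives \eqref{X1}.

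Next, $DX_1(a)[e]=\sA e-\sS\bar e$, where $q!\,\sA_{kk'}$ and $q!\,\sS_{kk'}$ are the space-time averages of $V^qE_{k'}\bar E_k$ and $V^q\bar E_{k'}\bar E_k$. These entries are real. As $q$ is odd, $V^q$ is purely imaginary, so $\sA$ is skew-symmetric. A monomial contributes to $\sS_{kk'}$ only if $L=k+k'$ and $Q=k^2+k'^2$, whence $2Q-L^2=(k-k')^2$. Here $|\tau|\le p-2$ is odd. The case $\tau=e_j$ would give $kk'=0$. Thus (N4) leaves only $\tau=e_k+e_{k'}-\tau_\ell$, where $k,k'$ are inputs of $\ell$ and $|\tau|=q$. The corresponding term is $\pa_{a_k}\pa_{a_{k'}}F_\ell$.
\end{proof}

\subsection{The cascade for the resonant system}

Let $a(t)$ solve $\dot a=X_1(a)$ with the initial datum, supported in $\Lambda$,
\[
a_k(0):=0\ \text{ if $k$ is an output},\qquad a_k(0):=\Big(\sum_\ell\nu_{\ell k}J^0_\ell\Big)^{1/2}\ \text{ otherwise}.
\]
By (N2) and (N3), $|a(0)|_s<\infty$.

\begin{proposition}{\bf (Resonant cascade)}\label{prop:casc}
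The solution $a(t)\in h^s$ exists for all $t\ge0$ and $\|a(t)\|_1$ is constant. Moreover
\begin{align}
&|a(t)|_\sigma\lesssim(1+t)^{\frac{\sigma-1}q}\log^C(2+t)\,,\qquad0\le\sigma\le s\,,\label{abound}\\
&-\frac1{10\,t}\le\sS(a(t))\le\frac8{5\,t}\quad\text{ on }h^0\,,\qquad t>0\,.\label{Sbound}
\end{align}
\end{proposition}

\begin{proof}
{\bf Step 1: positivity.} By Lemma \ref{lem:res} the solution is real and supported in $\Lambda$, and
\begin{equation}\label{ode}
\dot a_k=\Phi_{\ell(k)}-D_ka_k\,,\qquad D_k:=\sum_\ell\nu_{\ell k}F_\ell/a_k^2\,.
\end{equation}
The squares of the amplitudes of the clocks of $\ell$ have the same initial value and the same derivative. Calling $J_\ell(t)$ their common value, we obtain from \eqref{ode} and (N2)
\begin{equation}\label{J}
\dot J_\ell=-2F_\ell\,,\qquad a_k^2=\sum_\ell\nu_{\ell k}J_\ell-J_{\ell(k)}\,.
\end{equation}
By (N1) each $D_k$ is locally bounded in time. Hence the amplitudes of the modes which are not outputs stay positive. By induction, using the last property in (N1), all the $a_k$ are positive for $t>0$. So $J_\ell$ decreases, and $a_k^2\le C_*J^0_\ell$ for every mode $k$ of $\ell$. Thus $|a|_0$ is bounded, and the solution is global in $h^s$ by \eqref{tame}. The norm $\|a\|_1$ is conserved because $Q(\tau_\ell)=0$.
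\\[1mm]
{\bf Step 2: the time scale of a link.} Define
\[
t_\ell:=(J^0_\ell)^{-q/2},\qquad t_\ell':=(2/3)^{q/2}t_\ell\,,\qquad m_\ell(t):=(t+t_\ell)^{-2/q},\qquad\gamma_\ell:=r_\ell F_\ell/J_\ell\,.
\]
We claim that, for all $\ell$ and $t$,
\begin{equation}\label{claim}
0.95\,m_\ell\le J_\ell\le1.05\,m_\ell\,,\qquad t\gamma_\ell\le1.55\,.
\end{equation}
The monomial $F_\ell$ has at most $C_*$ factors which are not clocks. Therefore, by Step 1,
\begin{equation}\label{early}
\Phi_\ell\le C_*(J^0_\ell)^{\frac{p-1}2},\qquad F_\ell/a_k^2\le C_*/t_\ell\quad\text{for every input $k$ of $\ell$}.
\end{equation}
For large $p$, this proves \eqref{claim} when $t\le100\,t'_\ell$. On a bounded time interval all but finitely many links are covered in this way. By continuity, it suffices to prove \eqref{claim} on an interval $[0,t^*]$ where
\begin{equation}\label{weak}
0.9\,m_\ell\le J_\ell\le1.1\,m_\ell\,,\qquad t\gamma_\ell\le2\,,\qquad\forall\,\ell\,.
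\end{equation}
By \eqref{J}, \eqref{weak} and (N2), every mode $k$ of $\ell$ satisfies
\begin{equation}\label{up}
a_k^2\le C_*m_\ell\,.
\end{equation}
For $t\ge t_\ell'$ we have $t^{-2/q}\le\frac32\,2^{2/q}m_\ell$. If $k$ is an input of $\ell$, it follows that $J_{\ell(k)}\le1.1\,t^{-2/q}\le1.9\,J_\ell$. Since the inputs other than the clocks have multiplicity at least two, \eqref{J} and \eqref{weak} give
\begin{equation}\label{full}
a_k^2\ge\frac{J_\ell}{10}\,,\qquad\frac{F_\ell+F_{\ell(k)}}{a_k^2}\le\frac{C_*}{pt}\,,\qquad\text{for every input $k$ of $\ell$ and }t\ge t'_\ell\,.
\end{equation}
Using \eqref{early} for $t\le t'_\ell$, we deduce
\begin{equation}\label{D}
D_k\le\frac{C_*}{pt}\,,\qquad\forall\,k\in\Lambda\,,\quad t\in(0,t^*]\,.
\end{equation}

\noindent{\sc Lower bound for $J_\ell$.} At a time when $J_\ell=0.95\,m_\ell$, \eqref{up} gives
\[
-\dot J_\ell\le C_*\,0.95^{r_\ell/2}m_\ell^{p/2}<0.95\cdot\tfrac2q\,m_\ell^{p/2}=-0.95\,\dot m_\ell\,.
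\]
Since $J_\ell(0)=m_\ell(0)$, this barrier is never reached.

\smallskip
\noindent{\sc Upper bound for $J_\ell$.} Suppose that $J_\ell(t)\ge1.05\,m$, where $m:=m_\ell(t)$. As $J_\ell\le m_\ell(0)$, we have $t\ge2t_\ell$. On $[t/2,t]$, the monotonicity of $J_\ell$ and \eqref{full} give $\Phi_\ell\ge C_*^{-1}1.05^{r_\ell/2}m^{(p-1)/2}$. By \eqref{ode}, \eqref{D} and $tm^{q/2}\ge\frac12$,
\[
a_{c(\ell)}(t)\ge\frac t4\min_{[t/2,t]}\Phi_\ell\ge C_*^{-1}1.05^{r_\ell/2}m^{1/2}.
\]
For large $p$ this contradicts \eqref{up}.

\smallskip
\noindent{\sc Bound for $\gamma_\ell$.} Let $t\ge t_\ell'$. In $\dot\Phi_\ell/\Phi_\ell$ the clocks contribute $-\gamma_\ell$, and by \eqref{ode} and \eqref{full} the other inputs contribute at most $C_*/(pt)$. Set
\[
z:=(t-t_\ell')\gamma_\ell\,,\qquad\kappa:=(t-t'_\ell)\,\Phi_\ell/a_{c(\ell)}\,,
\]
and let $\mathcal D:=(t-t'_\ell)\frac d{dt}$. Since $\gamma_\ell=r_\ell\Phi_\ell a_{c(\ell)}/J_\ell$, formulas \eqref{ode}, \eqref{weak} and \eqref{D} give, with $\delta:=C_*/p$,
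\[
\mathcal Dz\le z(1+\delta-z+\kappa)\,,\qquad\mathcal D\kappa\le\kappa(1+\delta-z-\kappa)\,.
\]
Both functions vanish at $t'_\ell$. Adding the inequalities we get
\[
\mathcal D(z+\kappa)\le(z+\kappa)\big(1+\delta-\tfrac12(z+\kappa)\big)\,,
\]
so $z+\kappa\le2+2\delta$. Then $\mathcal Dz\le z(3+3\delta-2z)$, so $z\le\frac32(1+\delta)$. This gives $t\gamma_\ell\le1.55$ for $t\ge100\,t_\ell'$. We have proved \eqref{claim}, and hence \eqref{up} and \eqref{D} for all times.
\\[1mm]
{\bf Step 3: proof of \eqref{Sbound}.} By Lemma \ref{lem:res},
\[
\langle\sS\xi,\xi\rangle=\sum_\ell F_\ell\Big(\sum_k\nu_{\ell k}\frac{\xi_k}{a_k}\Big)^2-\sum_{k\in\Lambda}D_k\xi_k^2\,.
\]
The lower bound follows from \eqref{D}. For the upper bound we separate the clocks from the other inputs by $(x+y)^2\le1.03\,x^2+35\,y^2$. The Cauchy-Schwarz inequality gives
\[
\langle\sS\xi,\xi\rangle\le1.03\sum_\ell\gamma_\ell\sum_{k\text{ clock of }\ell}\xi_k^2+C_*\sum_{k\text{ not a clock}}D_k\xi_k^2\le\frac8{5t}\|\xi\|_0^2\,.
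\]
{\bf Step 4: proof of \eqref{abound}.} Let $\alpha:=(1+t)^{-1/q}$. Attach each mode $k$ to $\ell(k)$ if it is an output, and otherwise to a link of which it is an input. Let $\lambda_k^2$ be the weight of this link. If $\lambda_k\ge\alpha$, then $|k|^\sigma a_k\lesssim\alpha^{1-\sigma}$ by \eqref{up} and (N3). If $\lambda_k<\alpha$, then \eqref{early}, Step 1 and (N3) give
\[
|k|^\sigma a_k\lesssim t\,\lambda_k^{p-1-\sigma}\ \text{ for outputs},\qquad|k|^\sigma a_k\lesssim\lambda_k^{1-\sigma/(2s)}\ \text{ for the other modes}.
\]
Both exponents are positive, and both bounds are at most $\alpha^{1-\sigma}$ when $\lambda_k=\alpha$. Summing dyadically with (N2) we obtain \eqref{abound}.
\end{proof}

\subsection{Backward energy estimates}

\begin{proof}[{\bf Proof of Theorem \ref{thm:1}}]
By homogeneity, $\eps\,a(\eps^qt)$ also solves $\dot a=X_1(a)$. From now on we denote this solution by $a(t)$, with $\eps$ small, and we put $T:=t+\eps^{-q}$. By Proposition \ref{prop:casc},
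\begin{equation}\label{ascaled}
|a(t)|_0\lesssim\eps\,,\qquad|a(t)|_\sigma\lesssim T^{\frac{\sigma-1}q}\log^CT\,,\quad0\le\sigma\le s\,.
\end{equation}
The bound \eqref{Sbound} is invariant under this scaling, and the norm of $\sS$ is $\lesssim\eps^q$. Since $\sA$ is skew-symmetric, the backward flows of $\sA-\sS$ and $\sA+\sS$, from time $t'$ to time $t\le t'$, have norms on $h^0$ at most
\begin{equation}\label{flows}
C\,(T'/T)^{8/5}\qquad\text{and}\qquad C\,(T'/T)^{1/10}
\end{equation}
respectively, where $T':=t'+\eps^{-q}$. Fix $\delta:=\frac1{50(s+1)}$ and assume $q>(s+1)/\delta$.

Given $t_1>0$, let $\beta=a+e$ solve \eqref{NF} backwards with $e(t_1)=0$. We claim that it exists on $[0,t_1]$ and satisfies
\begin{equation}\label{boot}
\|e(t)\|_s\le T^{-0.95}.
\end{equation}
Consider an interval $[t_0,t_1]$ on which \eqref{boot} holds. There $|\beta|_0\lesssim\eps$, and
\[
\dot e=DX_1(a)[e]+X_2(a)+\mathcal R\,,
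\]
where
\[
\mathcal R:=\big(X_1(a+e)-X_1(a)-DX_1(a)[e]\big)+\big(X_2(a+e)-X_2(a)\big)+R(t,a+e)\,.
\]
By \eqref{tame}, \eqref{ascaled} and Lemma \ref{lem:av},
\[
\|X_2(a)\|_s\lesssim T^{-2+\delta},\qquad
\|\mathcal R\|_s\lesssim T^{-1+\delta}\|e\|_s^2+T^{-2+\delta}\|e\|_s+T^{-3+\delta}\lesssim T^{-2.9+\delta}.
\]
Write $e=\xi+i\eta$. Since $a$ is real, $X_2(a)$ is purely imaginary. Hence, by \eqref{DX1},
\begin{equation}\label{split}
\dot\xi=(\sA-\sS)\xi+\Re\mathcal R\,,\qquad\dot\eta=(\sA+\sS)\eta+{\rm Im}\,(X_2(a)+\mathcal R)\,.
\end{equation}
The entries $(k,k')$ of $\sA$ and $\sS$ are sums of products $a_{k_1}\cdots a_{k_q}$ with $k\mp k'=\pm k_1\pm\dots\pm k_q$. For such indices and $1\le\sigma\le s$,
\[
\big||k|^\sigma-|k'|^\sigma\big|\lesssim|k'|^{\sigma-1}\sum_j|k_j|^\sigma.
\]
So the commutators of $\sA$ and $\sS$ with the multiplier $|k|^\sigma$ map $h^{\sigma-1}$ to $h^0$, with norm $\lesssim|a|_0^{q-1}|a|_s\lesssim T^{-1+\delta}$. We multiply \eqref{split} by $|k|^\sigma$ and use Duhamel's formula with \eqref{flows}:
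\begin{align*}
\|\xi(t)\|_\sigma&\lesssim\int_t^{t_1}(T'/T)^{8/5}\Big(T'^{\,-2.9+\delta}+T'^{\,-1+\delta}\|\xi(t')\|_{\sigma-1}\Big)dt'\,,\\
\|\eta(t)\|_\sigma&\lesssim\int_t^{t_1}(T'/T)^{1/10}\Big(T'^{\,-2+\delta}+T'^{\,-1+\delta}\|\eta(t')\|_{\sigma-1}\Big)dt'\,.
\end{align*}
The last terms are absent for $\sigma=0$. By induction on $\sigma=0,\dots,s$ we obtain, uniformly in $t_1$,
\[
\|\xi(t)\|_\sigma\lesssim T^{-1.9+(\sigma+1)\delta},\qquad\|\eta(t)\|_\sigma\lesssim T^{-1+(\sigma+1)\delta}.
\]
Thus $\|e\|_s\lesssim T^{-0.98}$. Since $T\ge\eps^{-q}$, this improves \eqref{boot} for small $\eps$, and the claim follows.

Now let $t_1\to\infty$. The data $\beta(0)$ are bounded in $h^s$, so a subsequence converges in $\ell^1$. The corresponding solutions converge in $\ell^1$, locally uniformly in time, to a solution of \eqref{NF} which satisfies \eqref{boot} for all $t\ge0$. It is continuous in $h^s$, because the right hand side of \eqref{NF} is locally bounded in $h^s$. By Lemma \ref{lem:av}, $b:=\beta+Y_1+Y_2$ solves \eqref{X}, and by \eqref{tame}
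\[
\|b(t)-a(t)\|_s\lesssim T^{-0.95}.
\]
Therefore $u=i\mu B$ solves \eqref{NLS}, with $\|u(0)\|_s+\sup_t\|u(t)\|_{L^\infty}\lesssim\eps$. The norm $\|u(t)\|_1$ tends to $|\mu|\,\|a(0)\|_1>0$. The upper bounds in Theorem \ref{thm:1} follow from \eqref{ascaled}. The lower bound follows from
\[
\|u\|_\sigma\ge\|u\|_1^\sigma\,\|u\|_0^{1-\sigma},\qquad\|u(t)\|_0\le t^{-1/q+o(1)}.
\]
Renaming $\eps$ completes the proof.
\end{proof}

\appendix
\section{Construction of the network}

We prove Proposition \ref{prop:net}. The modes are chosen one after another, in stages $n\ge n_0-2$, where $n_0$ is large depending on $s$ and $p$. At stage $n$ we set $h=h_n:=2^{n/(20s)}$. An integer $k$ is \emph{below} a real number $z$ if it has the sign of $z$ and $h\le|z|-|k|\le2h$. This leaves at least $h-1$ consecutive possibilities. Until we have proved that the chosen integers are distinct, we regard the modes as labelled.

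\paragraph{Trunk and ladders.}
At stage $n$ we first choose a mode $k_n$ below $(-2)^n$, and we say that it has \emph{size} $2^n$. For $n\ge n_0$ it is an output, and its two \emph{predecessors} are $k_{n-1},k_{n-2}$, in this order.

A \emph{ladder with top $z$} consists of new modes $k^{(i)}$, $i=0,1,\dots$, chosen below $(-2)^{-i}z$, with sizes $2^{-i}|z|$. Those of size larger than $h^3$ are outputs, with predecessors $k^{(i+1)},k^{(i+2)}$. The ladder contains $k^{(0)}$, the predecessors of its outputs, and nothing else.

\paragraph{Links.}
Let $c$ be an output of size $Z>h^3$, with predecessors $k',k''$. We take $k'$ and $k''$ as inputs, with multiplicities $2$ and $8$. Let
\[
L_*:=c-\sum\nu_kk\,,\qquad Q_*:=c^2-\sum\nu_kk^2
\]
be the defects left by the inputs selected so far. Write $|c|=Z-d_0$, $|k'|=\frac Z2-d_1$ and $|k''|=\frac Z4-d_2$. Then $h\le d_0\le2h$ and $0.9\,h\le d_1,d_2\le2h$; the factor $0.9$ accounts for the variation of $h_n$ along the trunk. Hence
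\[
|L_*|\le C_*h\,,\qquad Q_*=Z(-2d_0+2d_1+4d_2)+O(h^2)\in[Zh,\,11Zh]\,.
\]
As long as $Q_*>h^4$, we attach to the link two new ladders with tops $\pm z$, where $z:=\frac12\sqrt{Q_*}$. We add their first modes $k^{(0)}$ as inputs of multiplicity $2$. This changes $L_*$ by at most $2h$, and replaces $Q_*$ by a number in $[3h\sqrt{Q_*},\,8h\sqrt{Q_*}]$. Thus $Q_*/(64h^2)$ is replaced by at most its square root. After at most $C_*$ steps we have
\begin{equation}\label{defects}
h^3\le Q_*\le h^4,\qquad|L_*|\le C_*h\,,\qquad L_*\equiv Q_*\ \text{mod }2\,.
\end{equation}
Let $r\ge p-C_*$ be $p-1$ minus the sum of the multiplicities used so far. We complete the link with $r$ clocks, chosen in
\[
\mathcal S:=\Big\{(j_1,\dots,j_r)\in\Z^r:\ \sum j_i=L_*\,,\ \sum j_i^2=Q_*\Big\}\,.
\]
Still at stage $n$, we build in the same way the links of all the outputs in the attached ladders. Their tops satisfy $z^2\le3Zh$, so $z\le Z^{3/4}$. Hence the recursion has depth at most $C_*$, and stage $n$ creates at most $n^C$ modes, all of modulus at most $2^n$. Property (N1) holds by construction.

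\paragraph{Weights.}
The link with output $k_n$ receives the weight $4^{-n}$. The other weights are defined by the identity in (N2), which holds on the trunk because $2\cdot4^{-1}+8\cdot4^{-2}=1$.

Consider a ladder attached to a link of weight $J$ whose output has size $Z$. The weights of its links satisfy
\[
J^{(0)}=2J,\qquad J^{(1)}=4J,\qquad J^{(i)}=2J^{(i-1)}+8J^{(i-2)}.
\]
So $2J^{(i-1)}\le J^{(i)}\le6J^{(i-1)}$ and $J^{(i)}\le2\cdot4^iJ$. In particular
\[
(2^{-i}z)^2J^{(i)}\le\frac{6h}Z\,Z^2J\,.
\]
By induction, the weight of a link times the square of the size of its output is at most $1$. For the ladder links of stage $n$ it is at most $6h2^{-n}$. All the weights of stage $n$ are therefore at most $2^{-n}$. Apart from $k_{n_0-2}$ and $k_{n_0-1}$, the modes of stage $n$ which are not outputs have modulus at most $h^3\le2^{n/(4s)}$. This proves (N2) and (N3).

\smallskip

It remains to make the choices so that (N4) holds. We first show that $\mathcal S$ is large and well spread. Let $H:=\sqrt{Q_*}$, so that $\mathcal S\subset[-H,H]^r$.

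\begin{lemma}\label{lem:clocks}
Assume \eqref{defects}. Then $\mathcal S\neq\emptyset$. The proportion of its elements for which $r-4$ given coordinates take given values is at most $H^{-(r-4)+o(1)}$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $r_3(M)$ be the number of representations of $M$ as a sum of three squares. It is classical that $r_3(M)\le M^{1/2+o(1)}$. By the theorems of Gauss and Siegel, $r_3(M)\ge M^{1/2-o(1)}$ for $M\equiv3$ mod $8$; see \cite{G}.

Following Cauchy, we associate with four integers of sum $A_1$ and sum of squares $A_2$ the numbers
\[
x_1=j_1+j_2-j_3-j_4\,,\qquad x_2=j_1-j_2+j_3-j_4\,,\qquad x_3=j_1-j_2-j_3+j_4\,.
\]
They determine the quadruple and satisfy $x_1^2+x_2^2+x_3^2=4A_2-A_1^2$. So any $r-4$ coordinates have at most $H^{1+o(1)}$ completions in $\mathcal S$.

If $A_1,A_2$ are odd, then $4A_2-A_1^2\equiv3$ mod $8$. In every representation the $x_i$ are odd, and exactly one sign of $x_3$ gives $4\mid A_1+x_1+x_2+x_3$, which is the condition for the $j_i$ to be integers. Choose $j_5,\dots,j_r$ of modulus at most $H/(2r)$ so that $A_1=L_*-\sum_{i\ge5}j_i$ is odd. By \eqref{defects}, $A_2$ is odd and $4A_2-A_1^2\ge H^2$. Hence $\#\mathcal S\ge H^{r-3-o(1)}$.
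\end{proof}

\paragraph{Exclusion of the other resonances.}
Call $\tau$ \emph{reduced} if $|\tau|\le2p$ and $\tau$ vanishes on at least four clocks of every link. Let $\tau\ne0$ be reduced and let $k$ be the last mode of its support, the clocks of a link being ordered arbitrarily. Write $\tau=me_k+\tau'$. Then $\tau'$ is reduced. Put $L':=L(\tau')$ and $Q':=Q(\tau')$. We forbid the values of $k$ for which
\begin{itemize}
\item[(a)] $L(\tau)=0$;
\item[(b)] $L(\tau)^2=Q(\tau)$, unless $m=1$ and $L'=0$;
\item[(c)] $2Q(\tau)-L(\tau)^2$ is a square, unless $m=1$ and $L'^2=Q'$, or $m=2$ and $L'=0$.
\end{itemize}

\begin{lemma}\label{lem:forb}
Let $k$ be a mode of stage $n$, and fix the values of the earlier modes. In any interval of length $W\ge1$ contained in $[-2^n,2^n]$, the vector $\tau$ forbids at most $2^{o(n)}\sqrt W$ values of $k$.
\end{lemma}

\begin{proof}
Conditions (a) and (b) are nontrivial equations of degree at most two in $k$. For (c) we count the solutions of
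\[
m(2-m)k^2-2mL'k+2Q'-L'^2=x^2,\qquad x\ge0\,.
\]
All the integers involved are $\lesssim4^n$, so those which are nonzero have $2^{o(n)}$ divisors.

If $m\notin\{1,2\}$, let $\Delta:=m(m-2)>0$. Then $(\Delta k+mL')^2+\Delta x^2$ is a given integer, and there are $2^{o(n)}$ solutions.

If $m=1$, then $x^2-(k-L')^2=2(Q'-L'^2)\ne0$, and there are again $2^{o(n)}$ solutions.

If $m=2$, let $M:=4|L'|\ne0$. Distinct $k$ give distinct $x$, and these lie in an interval of length $\sqrt{MW}$. Given one solution $x_0$, any other satisfies $M\mid(x-x_0)(x+x_0)$. So $x\equiv\pm x_0$ modulo a divisor of $M$ which is at least $\sqrt M$. This leaves at most $2^{o(n)}\sqrt W$ values.
\end{proof}

At stage $n$, each mode is the last one for at most $n^C$ reduced vectors. If it is not a clock, Lemma \ref{lem:forb} shows that the proportion of forbidden choices is at most $n^C2^{o(n)}h^{-1/2}$.

The clocks of a link are chosen together. For a reduced $\tau$ whose last mode is one of them, discard four clocks on which $\tau$ vanishes. By Lemma \ref{lem:forb}, at most $2^{o(n)}H^{r-4-1/2}$ values of the other $r-4$ clocks are forbidden by $\tau$. By Lemma \ref{lem:clocks}, the proportion of forbidden elements of $\mathcal S$ is again at most $n^C2^{o(n)}h^{-1/2}$.

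For $n_0$ large these proportions are less than one. We can thus make every choice avoiding all the forbidden values. Then, for reduced vectors, we obtain successively:
\begin{itemize}
\item by (a), $L(\tau)=0$ only if $\tau=0$; in particular the modes are nonzero and distinct;
\item by (b), $L(\tau)^2=Q(\tau)$ only if $\tau$ is $0$ or some $e_k$;
\item by (c), $2Q(\tau)-L(\tau)^2$ is a square only if $\tau$ is $0$, some $e_k$, or some $e_k+e_{k'}$.
\end{itemize}

Finally, let $|\tau|\le p-1$, and suppose that $\tau$ is not reduced. Since $r_\ell\ge p-C_*$, there is exactly one link $\ell$ such that $\tau$ vanishes on fewer than four of its clocks. Then $\tau$ equals $1$ on four clocks of $\ell$, or $-1$ on four of them, because otherwise $|\tau|\ge2(r_\ell-9)>p$. Hence one of the vectors $\tau\mp\tau_\ell$ is reduced, and it has the same $L$ and $Q$ as $\tau$. This proves (N4), and with it Proposition \ref{prop:net}.\qed

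\begin{thebibliography}{99}
\small
\bibitem{AH} C. Audiard, B. Haspot, Global well-posedness of the Euler-Korteweg system for small irrotational data, Comm. Math. Phys. 351 (2017).
\bibitem{BDD} S. Benzoni-Gavage, R. Danchin, S. Descombes, On the well-posedness for the Euler-Korteweg model in several space dimensions, Indiana Univ. Math. J. 56 (2007).
\bibitem{BMM} M. Berti, A. Maspero, F. Murgante, Local well posedness of the Euler-Korteweg equations on $\T^d$, J. Dynam. Differential Equations 33 (2021).
\bibitem{BS} J. Bona, R. Sachs, Global existence of smooth solutions and stability of solitary waves for a generalized Boussinesq equation, Comm. Math. Phys. 118 (1988).
\bibitem{B1} J. Bourgain, Aspects of long time behaviour of solutions of nonlinear Hamiltonian evolution equations, Geom. Funct. Anal. 5 (1995).
\bibitem{B2} J. Bourgain, On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE, Int. Math. Res. Not. (1996).
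\bibitem{B3} J. Bourgain, Problems in Hamiltonian PDE's, Geom. Funct. Anal., Special Volume (2000).
\bibitem{CGIS} Y. Cacchi\`o, F. Giuliani, F. Iandoli, R. Scandone, Long time strong Sobolev instability for quasilinear NLS, arXiv:2609.37593.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010).
\bibitem{FIM} R. Feola, F. Iandoli, F. Murgante, Long-time stability of the quantum hydrodynamic system on irrational tori, Math. Eng. 4 (2022).
\bibitem{GG} P. G\'erard, S. Grellier, The cubic Szeg\H o equation and Hankel operators, Ast\'erisque 389 (2017).
\bibitem{GS} F. Giuliani, R. Scandone, Energy cascade and Sobolev norms inflation for the quantum Euler equations on tori, Adv. Math. 479 (2025).
\bibitem{G} E. Grosswald, Representations of Integers as Sums of Squares, Springer, 1985.
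\bibitem{GHP} M. Guardia, E. Haus, M. Procesi, Growth of Sobolev norms for the analytic NLS on $\T^2$, Adv. Math. 301 (2016).
\bibitem{GK} M. Guardia, V. Kaloshin, Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation, J. Eur. Math. Soc. 17 (2015).
\bibitem{H} Z. Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, Modified scattering for the cubic Schr\"odinger equation on product spaces and applications, Forum Math. Pi 3 (2015).
\bibitem{KP} N. Katz, N. Pavlovi\'c, Finite time blow-up for a dyadic model of the Euler equations, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{K} S. Kuksin, Oscillations in space-periodic nonlinear Schr\"odinger equations, Geom. Funct. Anal. 7 (1997).
\bibitem{MM} A. Maspero, F. Murgante, One dimensional energy cascades in a fractional quasilinear NLS, arXiv:2408.01097.
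\bibitem{T} T. Tao, Finite time blowup for an averaged three-dimensional Navier-Stokes equation, J. Amer. Math. Soc. 29 (2016).
\end{thebibliography}

\end{document}
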